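\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{externaltheorem}{External theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\title[The converse of the Lagrange--Dirichlet theorem]{The converse of the Lagrange--Dirichlet theorem for real analytic potentials}
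\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 34D20; Secondary 37J25, 70H14, 32B20}
\keywords{Analytic potential, Lagrange--Dirichlet theorem, total instability, non-strict minimum, Lipschitz selection, Hahn series}
\begin{document}
\begin{abstract}
We prove that an equilibrium of a mechanical system with real analytic potential and smooth kinetic energy is Lyapunov stable if and only if it is a strict local minimum of the potential. The number of degrees of freedom is arbitrary. When the equilibrium is not a local minimum, we also prove total instability, as conjectured by Palamodov, and obtain a zero-energy asymptotic motion. These two conclusions hold for every \(C^2\) kinetic metric.

The proofs use vector fields adapted to the potential. Resolution of singularities supplies them on configurations of \(2^n\) points, and the Fefferman--Shvartsman finiteness principle then supplies them everywhere. At a non-minimum, such a field gives a virial inequality. At a non-strict minimum, it shows that slow trajectories follow a formal constrained motion on the singular set of minima.
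\end{abstract}
\maketitle

\section{Introduction}
This paper settles the inversion problem for the Lagrange--Dirichlet theorem when the potential is real analytic. Let \(U\) be real analytic near \(0\in\R^n\), with \(U(0)=0\) and \(dU(0)=0\), and let \(g\) be a Riemannian metric near \(0\). The Lagrangian \(\frac12g(q)[\dot q,\dot q]-U(q)\) has the equation of motion
\begin{equation}\label{eq:motion}
 g(q)\ddot q+\Gamma(q)[\dot q,\dot q]=-\nabla U(q),
\end{equation}
where \(\nabla\) is the Euclidean gradient and \(\Gamma[v,v]=(\partial_vg)v-\frac12\nabla(g[v,v])\). The energy \(E=\frac12|\dot q|_g^2+U(q)\) is conserved, so a strict local minimum of \(U\) is a stable equilibrium. Lyapunov asked whether there are any other stable equilibria. For smooth potentials there are, as Painlev\'e showed. For analytic potentials we prove that there are none.

\begin{theorem}\label{thm:main}
Let \(n\ge1\), let \(U\) be real analytic with \(dU(0)=0\), and let \(g\) be of class \(C^\infty\). The equilibrium \((0,0)\) of \eqref{eq:motion} is Lyapunov stable if and only if \(0\) is a strict local minimum of \(U\).
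\end{theorem}

If \(U\) takes negative values arbitrarily near zero, more is true.

\begin{theorem}\label{thm:total}
Let \(U\) be real analytic with \(U(0)=0\) and \(dU(0)=0\), and let \(g\) be of class \(C^2\). Suppose that \(0\) is not a local minimum of \(U\).
\begin{enumerate}
\item There is \(\epsilon>0\) such that no motion of energy \(E<0\) stays in \(\{|q|<\epsilon\}\) during a time interval longer than \(\pi|E|^{-1/2}\).
\item There is a zero-energy motion \(q:[0,+\infty)\to\{U<0\}\) of finite length such that \(|q(t)|+|\dot q(t)|=O(t^{-\gamma})\) as \(t\to+\infty\), for some \(\gamma>0\).
\end{enumerate}
\end{theorem}

The escape of all negative-energy motions from one fixed neighborhood is called \emph{total instability}. Neither theorem makes any assumption on the critical set or on a jet of \(U\). Theorem~\ref{thm:main} shows in particular that stability does not depend on the kinetic energy, which is false for smooth potentials \cite{BB}.

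Stability refers to forward time. To disprove it we find \(\epsilon_0>0\) and motions whose initial states tend to \((0,0)\), each of which later satisfies \(|q|\ge\epsilon_0\). At a non-strict minimum all nearby zero-energy motions are constant, so these motions cannot come from reversing an asymptotic one.

\subsection{Related results}
Histories of the problem are given in \cite{Pal20,Bur25}. With two degrees of freedom, the analytic converse follows from work of Palamodov \cite{Pal77}, Taliaferro \cite{Tal80}, Kozlov \cite{Koz81}, and Laloy and Peiffer \cite{LP82}. In higher dimensions the classical criteria, from Lyapunov \cite{Lya} to Kozlov and Palamodov \cite{KP82}, impose conditions on the first nonzero homogeneous term of \(U\).

The closest earlier result is due to Yuan \cite{Yuan}. For the Euclidean metric he constructs a zero-energy asymptotic motion at every analytic critical point which is not a local minimum. This solves Arnold's Problem 1971-4 \cite{Arnold}. His theorem does not cover other kinetic metrics, total instability, or non-strict minima. Theorems~\ref{thm:main} and~\ref{thm:total} cover all three. Our proof of Theorem~\ref{thm:total} is independent of his, but our treatment of non-strict minima borrows his method of matched minima in a Hahn field.

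Total instability for analytic potentials was announced by Palamodov \cite[Theorem~2.1]{Pal95}, who proposed to construct a suitable vector field by resolution of singularities. A proof was also claimed in the preprint \cite{Bur21}. The later paper \cite{Bur25} lists even Arnold's problem as open, and we use no result from either announcement. Palamodov \cite{Pal20} proves total instability when the first homogeneous term has no nonzero real critical point. Burgos \cite{Bur25} proves it for generic potentials and in some degenerate cases, and allows a weak magnetic field.

For non-strict minima in arbitrary dimension, Burgos, Maderna and Paternain \cite{BMP} treat a class of potentials whose minima form a smooth hypersurface. Burgos and Paternain give a criterion in terms of a linear partial differential equation \cite{BP1}. In dimension three they prove instability on an open dense subset of the non-strict minima \cite{BP2}.

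\subsection{Construction and proof structure}
The field \(\sum u_i\log(1/|u_i|)\,\partial_i\) sends each monomial \(F\) to \(F\log(1/|F|)\). By resolution of singularities, any finite family of analytic functions admits such a tangent vector at each point, up to an error \(O(|F|)\). These vectors need not vary regularly with the point. We therefore apply the observation on the space of configurations \((x_1,\ldots,x_m)\), and include the coordinates of all differences \(x_a-x_b\) in the family. This controls difference quotients on \(m\) points at a time. By a theorem of Fefferman and Shvartsman \cite{FS}, Lipschitz control on \(m=2^n\) points suffices.

At a non-minimum we obtain in this way a field \(A\) with
\[
 dU(A)=U\bigl(\log(1/|U|)+O(1)\bigr)
\]
whose derivative has positive symmetric part near zero. The virial \(g[A,\dot q]\), used in this problem by Chetaev and Palamodov, then increases along motions of nonpositive energy.

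At a non-strict minimum we rescale time as in \cite{BMP}, so that the potential becomes \(U/h\) with \(h\to0\). This is the strong-constraint limit of Rubin and Ungar \cite{RU}, but the constraint \(Z=\{U=0\}\) is singular. We find a formal motion which leaves the origin inside \(Z\) and is pressed against \(Z\) by its own inertia. It has convergent approximations of every order \(N\). A second adapted field shows that deviations from these approximations grow at most like a power of time, with an exponent independent of \(N\). For large \(N\), true motions therefore follow the approximation over a fixed distance.

Section~\ref{sec:log} contains the two common tools. Sections~\ref{sec:euler} and~\ref{sec:virial} prove Theorem~\ref{thm:total}. Sections~\ref{sec:hahn} and~\ref{sec:support} construct the formal motion, and Section~\ref{sec:transport} constructs its approximations and the second field. Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Section~\ref{sec:examples} gives examples and states the limits of the results.

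\section{Logarithmic vectors and Lipschitz selection}\label{sec:log}

After a linear change of coordinates, \(g(0)=I\). Write \(B_r\) for the open ball of radius \(r\) about \(0\in\R^n\). Fix \(r_0<1/2\) such that \(U\) is analytic near \(\overline B_{2r_0}\), with \(|dU|\le1\) and \(\frac12I\preceq g\preceq2I\) on that ball. Throughout, \(m=2^n\).

\emph{Definable} means definable with real parameters in the o-minimal structure \(\R_{\rm an}\), that is, globally subanalytic. We use curve selection, \(C^1\) cell decomposition, and uniform finiteness in definable families \cite{vdD,BM}.

\subsection{Logarithmic vectors}
The next statement is obtained by uniformizing \(S\) and then transforming the product of the nonzero coordinate functions to normal crossings.

\begin{externaltheorem}[Hironaka; Bierstone--Milman {\cite[Theorem~0.1 and \S4]{BM}}]
Let \(S\subset\R^l\) be compact and subanalytic. There are finitely many maps \(\varpi\) with values in \(S\), each analytic on a neighborhood of some cube \([-1,1]^k\), such that the images of the cubes cover \(S\). Each coordinate of each \(\varpi\) is either identically zero or a monomial times a nowhere vanishing analytic function.
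\end{externaltheorem}

\begin{lemma}\label{lem:log}
Let \(G\subset\R^d\) be bounded, open and definable. Let \(\FF\) be a finite family of bounded definable \(C^1\) functions on \(G\).
\begin{enumerate}
\item[(a)] There is \(C\) such that every \(a\in G\) admits a vector \(\zeta\) with
\[
 \bigl|dF(a)\zeta-F(a)\log(1/|F(a)|)\bigr|\le C|F(a)|\qquad(F\in\FF).
\]
Here \(0\log(1/0)=0\).
\item[(b)] Let \(t\in\FF\) be positive. There are \(C,\delta>0\) such that every \(a\in G\) with \(t(a)<\delta\) admits a vector \(\zeta\) with
\[
 |\zeta|\le C,\qquad dt(a)\zeta=t(a),\qquad |dF(a)\zeta|\le C|F(a)|\quad(F\in\FF).
\]
\item[(c)] Let \(\pi:\R^d\to\R^l\) be a coordinate projection. For almost every \(p\in\R^l\) there is \(C(p)\) such that every \(a\in G\cap\pi^{-1}(p)\) admits a linear right inverse \(\zeta\) of \(\pi\) with
\[
 |dF(a)\zeta(v)|\le C(p)|v||F(a)|\qquad(F\in\FF,\ v\in\R^l).
\]
\end{enumerate}
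\end{lemma}
\begin{proof}
Apply the external theorem to the closure of the graph of \((F)_{F\in\FF}\), and write \(\varpi=(\varpi_0,(\varpi_F))\). Given \(a\in G\), choose \(\varpi\) and a point \(u\) of its cube with \(\varpi_0(u)=a\). Near \(u\), the map \(\varpi_0\) has values in \(G\), so \(\varpi_F=F\circ\varpi_0\) by continuity of \(F\). Put \(\zeta_i=u_i\partial_i\varpi_0(u)\). These vectors are uniformly bounded. If \(\varpi_F\) is \(u^\alpha\) times a unit, then, uniformly in \(a\),
\begin{equation}\label{eq:log-basic}
 dF(a)\zeta_i=\bigl(\alpha_i+O(|u_i|)\bigr)F(a).
\end{equation}
If \(\varpi_F\equiv0\), then \(F(a)=dF(a)\zeta_i=0\).

For (a), take \(\zeta=\sum_{u_i\ne0}\log(1/|u_i|)\zeta_i\). The numbers \(|u_i|\log(1/|u_i|)\) are bounded, and \(\sum\alpha_i\log(1/|u_i|)=\log(1/|F(a)|)+O(1)\) when \(F(a)\ne0\).

For (b), let \(\alpha\) be the exponent of \(\varpi_t\). If \(t(a)\) is small, some index \(i\) has \(\alpha_i\ge1\) and \(|u_i|\) small. Then \(dt(a)\zeta_i\ge t(a)/2\), and a bounded multiple of \(\zeta_i\) works.

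For (c), apply Sard's theorem to the restrictions of the maps \(\pi\circ\varpi_0\) to all coordinate subspaces, and let \(p\) be a regular value of all of them. The vectors \(u_i\partial_i\) span the smallest coordinate subspace containing \(u\). Hence the linear map \(c\mapsto\sum c_iu_i\partial_i(\pi\circ\varpi_0)(u)\) is onto whenever \(\pi\varpi_0(u)=p\). Such points of the cube form a compact set, so these maps have uniformly bounded right inverses. Now use \eqref{eq:log-basic}.
\end{proof}

\subsection{The finiteness principle}
A \emph{selection} of a family of sets \(\KK(x)\) is a map \(Y\) with \(Y(x)\in\KK(x)\).

\begin{externaltheorem}[Fefferman--Shvartsman {\cite[Theorem~1.1]{FS}}]
Assign a nonempty compact convex set \(\KK(x)\subset\R^n\) to each point of a metric space. Suppose that every subset with at most \(2^n\) points admits an \(L\)-Lipschitz selection. Then the whole space admits a \(\gamma_nL\)-Lipschitz selection, where \(\gamma_n\) depends only on \(n\).
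\end{externaltheorem}

Our metric spaces are infinite, so it is enough to consider subsets with exactly \(m\) points.

\section{A logarithmic Euler field}\label{sec:euler}

Put \(f=-U\), and assume \(f\not\equiv0\). Note that \(|f(x)|\le|x|\).

\begin{proposition}\label{prop:euler}
There are \(r_1,C>0\) with the following property. On \(\Omega_f=\{x\in B_{r_1}:f(x)\ne0\}\) there are a smooth function \(\Phi\) and a \(C\)-Lipschitz field \(Y\) such that \(A=\nabla\Phi+Y\) satisfies
\begin{gather}
 |A(x)-x\log(1/|x|)|\le C|x|,\label{eq:A-size}\\
 \bigl|df(A)-f\log(1/|f|)\bigr|\le C|f|,\label{eq:A-euler}\\
 \bigl(\log(1/|x|)-C\bigr)I\preceq\nabla^2\Phi(x)\preceq\bigl(\log(1/|f(x)|)+C\bigr)I.\label{eq:A-hessian}
\end{gather}
\end{proposition}

The function \(\Phi\) is an explicit sum over scales. The field \(Y\) comes from the finiteness principle.

\subsection{Distances to the strata}
Consider a filtration \(X^0\subset\cdots\subset X^n=X\) by compact subanalytic sets such that each \(S^j=X^j\setminus X^{j-1}\) is empty or an analytic manifold of dimension \(j\). A vector field on a subset of \(X\) is \emph{stratified} if it is tangent to \(S^j\) at points of \(S^j\). We need Mostowski's Lipschitz stratifications only through their extension property.

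\begin{externaltheorem}[Parusi\'nski {\cite[\S1]{Par94}, \cite[Proposition~1.5]{Par88}}]
Let \(X\) be a compact subanalytic set of dimension \(n\) in a Euclidean space, and fix finitely many compact subanalytic subsets. There is a filtration as above for which each given subset is a union of connected components of the \(S^j\), and there is a constant \(C\) with the following property. Let \(X^{j-1}\subset W\subset X^j\). Every \(L\)-Lipschitz stratified field on \(W\), bounded by \(L'\) on the points of \(W\) in the lowest nonempty skeleton, extends to a \(C(L+L')\)-Lipschitz stratified field on \(X^j\).
\end{externaltheorem}

Identify \(\R^n\) with \(\R^n\times\{0\}\), and let \(\Pi:\R^{n+1}\to\R^n\) be the orthogonal projection. Let \(X\) be the union of \(\overline B_{r_0}\) and the graph of \(f\) over \(\overline B_{r_0}\). Stratify \(X\) compatibly with these two sets and with \(\{0\}\), and put \(d_j(x)=\dist(x,X^j)\). Then \(0\in X^0\), and \(d_n=0\) on \(B_{r_0}\).

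Let \(j\ge1\), \(z\in S^j\), and let \(e\in T_zS^j\) be a unit vector. Extend the field equal to \(0\) on \(X^{j-1}\) and to \(e\) at \(z\) through the successive skeleta. This gives a stratified field \(\xi\) on \(X\) such that, for \(y\in B_{r_0}\),
\begin{equation}\label{eq:xi}
 \xi(z)=e,\qquad \Lip\xi\le\frac C{d_{j-1}(z)},\qquad
 \xi(y)\in\R^n,\qquad |df(y)\xi(y)|\le\frac{C|f(y)|}{d_{j-1}(z)}.
\end{equation}
For the last estimate, note that the covector \((df(y),-1)\) annihilates \(\xi(y,f(y))\), and that the points \((y,0)\) and \((y,f(y))\) are at distance \(|f(y)|\).

Choose \(r_1<r_0/10\) such that \(d_0(y)=|y|\) on \(B_{3r_1}\). The set of \emph{scales} is \(\RR=\{r_1\exp(-k):k=0,1,2,\ldots\}\). For \(r\in\RR\) and \(y\in B_{3r_1}\), let \(j\) be the least index with \(d_j(y)\le2r\), and set
\[
 \psi_r(y)=\begin{cases}\frac12d_j(y)^2,&|f(y)|\le2r,\\0,&|f(y)|>2r.\end{cases}
\]
Let \(\varphi_r\) be the convolution of \(\psi_r\) with a standard radial mollifier supported in \(B_r\). Since \(0\le\psi_r\le2r^2\),
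\begin{equation}\label{eq:mollify}
 |\nabla^k\varphi_r|\le Cr^{2-k}\quad\text{on }B_{r_1},\qquad k=1,2,3.
\end{equation}
Two ranges of scales are explicit. For \(x\in B_{r_1}\),
\begin{equation}\label{eq:explicit}
 (\nabla\varphi_r(x),\nabla^2\varphi_r(x))=
 \begin{cases}(x,I),&r\ge|x|,\\(0,0),&r<|f(x)|/3.\end{cases}
\end{equation}
Indeed, on \(x+B_r\) we have \(\psi_r(y)=|y|^2/2\) in the first case and \(\psi_r=0\) in the second.

At the other scales, \(I-\nabla^2\varphi_r\) is close to a matrix whose columns are directions in which \(\log|f|\) varies slowly. The errors are summable over the scales.

\begin{lemma}\label{lem:scales}
For \(x\in B_{r_1}\) and \(r\in\RR\) there are a number \(\beta=\beta_x(r)\ge0\) and a field \(M=M_{x,r}\) of \(n\times n\) matrices on \(B_{r_0}\) such that
\begin{gather}
 -\beta I\preceq\nabla^2\varphi_r(x)\preceq(1+\beta)I,\qquad
 \|\nabla^2\varphi_r(x)+M(x)-I\|\le\beta,\label{eq:scale1}\\
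 \Lip M\le C/r,\qquad |df(y)M(y)|\le C|f(y)|/r\quad(|y-x|\le r).\label{eq:scale2}
\end{gather}
Moreover \(\sum_{r\in\RR}\beta_x(r)\le C\). The constant is independent of \(x\) and \(r\).
\end{lemma}
\begin{proof}
If \(r\ge|x|\), take \(M=0\) and \(\beta=0\). If \(r<|f(x)|/3\), take \(M=I\) and \(\beta=0\). For any other scale, let \(j\ge1\) be the least index with \(d_j(x)\le r\), and put \(R=d_{j-1}(x)>r\). Fix a small \(c>0\), depending only on the stratification. Among these scales, boundedly many satisfy \(r<|f(x)|\) or \(r>cR\). For them take \(M=0\) and let \(\beta\) be a large constant. It remains to treat, for each \(j\), the range
\begin{equation}\label{eq:range}
 \max\{|f(x)|,d_j(x)\}\le r\le cR.
\end{equation}
In this range \(\psi_r=d_j^2/2\) on \(x+B_r\).

Choose a point \(x_*\in X^j\) nearest to \(x\), independently of \(r\). Then \(x_*\in S^j\) and \(d_{j-1}(x_*)\ge R/2\). Let \(T=T_{x_*}S^j\), let \(P\) and \(P^\perp\) be the orthogonal projections onto \(T\) and \(T^\perp\), and let \(e_1,\ldots,e_j\) be an orthonormal basis of \(T\). Extend these vectors to fields \(\xi_i\) as in \eqref{eq:xi}.

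Let \(\mathcal B\subset\R^{n+1}\) be the open ball of radius \(10cR\) about \(x\). The manifold \(S^j\cap\mathcal B\) is closed in \(\mathcal B\). Its tangent space at \(z\) has the basis \(\xi_i(z)=e_i+O(|z-x_*|/R)\). For small \(c\), the restriction of \(P\) to this manifold is therefore a local diffeomorphism onto an open subset of \(T\). The inverse of its differential is \(v\mapsto v+O(|v||z-x_*|/R)\), and has norm at most \(2\). Suppose \(z\in S^j\), \(|z-x|\le3r\), \(v\in T\), and \(|v|\le3r\). The segment from \(Pz\) to \(Pz+v\) then lifts to a path in \(S^j\) from \(z\) to a point \(z'\) with
\begin{equation}\label{eq:lift}
 |z'-x|\le9r,\qquad Pz'=Pz+v,\qquad z'=z+v+O(r^2/R).
\end{equation}

The slice \(\Sigma=S^j\cap\mathcal B\cap(x+T^\perp)\) is discrete and independent of \(r\). It belongs to a fixed definable family, so its cardinality is uniformly bounded. Put
\[
 \beta'=\frac rR+\frac{d_j(x)}r+\sum_{z'\in\Sigma,\ |z'-x|\le9r}\frac{|z'-x|}r.
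\]
The sum of \(\beta'\) over the range \eqref{eq:range} is uniformly bounded, since it consists of boundedly many geometric sums with bounded terms.

Let \(y\in x+B_r\). Using \eqref{eq:lift} with \(z=x_*\) and \(v=P(y-x_*)\) gives
\[
 d_j(y)\le|P^\perp(y-x)|+C\beta'r.
\]
Conversely, a point \(z\in X^j\) nearest to \(y\) satisfies \(|z-x|\le3r\), and so lies in \(S^j\). With \(v=P(x-z)\), the point \(z'\) of \eqref{eq:lift} belongs to \(\Sigma\). Hence \(|P^\perp(z-x)|\le C\beta'r\), and
\[
 |P^\perp(y-x)|\le d_j(y)+C\beta'r.
\]
Thus \(\psi_r(y)=\frac12|P^\perp(y-x)|^2+O(\beta'r^2)\) on \(x+B_r\). Mollification yields
\[
 \nabla^2\varphi_r(x)=I-\sum_i(\Pi e_i)(\Pi e_i)^T+O(\beta'),
\]
and the main term lies between \(0\) and \(I\). Define \(M(y)=\sum_i\xi_i(y)(\Pi e_i)^T\). Since \(\xi_i(x)=\Pi\xi_i(x)=\Pi e_i+O(r/R)\), we obtain \eqref{eq:scale1} with \(\beta=C\beta'\). Finally, \eqref{eq:scale2} follows from \eqref{eq:xi}.
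\end{proof}

\subsection{The Lipschitz correction}
\begin{proof}[Proof of Proposition~\ref{prop:euler}]
Put \(\Phi=\sum_{r\in\RR}\varphi_r\), a locally finite sum on \(\Omega_f\). Equations \eqref{eq:mollify}--\eqref{eq:scale1} give \eqref{eq:A-hessian} and \(\nabla\Phi(x)=x\log(1/|x|)+O(|x|)\). It remains to find, for some \(C\), a Lipschitz selection of the compact convex sets
\[
 \KK(x)=\Bigl\{Y:\ |Y|\le C|x|,\ \
 \bigl|df(x)(\nabla\Phi(x)+Y)-f(x)\log\tfrac1{|f(x)|}\bigr|\le C|f(x)|\Bigr\}.
\]
Take distinct points \(x_1,\ldots,x_m\in\Omega_f\). Put \(x_0=0\) and \(x_{ab}=x_a-x_b\). All constants below are independent of these points.

Apply Lemma~\ref{lem:log}(a) on \((B_{r_1})^m\) to the functions \(f(x_a)\) and the coordinates of all \(x_{ab}\), \(0\le a,b\le m\). We obtain vectors \(\zeta_1,\ldots,\zeta_m\) such that, with \(\zeta_0=0\),
\begin{equation}\label{eq:zeta}
 \begin{aligned}
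 df(x_a)\zeta_a&=f(x_a)\log(1/|f(x_a)|)+O(|f(x_a)|),\\
 \zeta_a-\zeta_b&=x_{ab}\log(1/|x_{ab}|)+O(|x_{ab}|).
 \end{aligned}
\end{equation}
The second line uses \(|s|\log(|x_{ab}|/|s|)\le|x_{ab}|\) for each coordinate \(s\) of \(x_{ab}\).

For \(r\in\RR\) put
\[
 \alpha(r)=\sum_{a\ne b}\min\Bigl\{\frac r{|x_{ab}|},\frac{|x_{ab}|}r\Bigr\},\qquad
 \beta(r)=\sum_a\beta_{x_a}(r).
\]
Both have uniformly bounded sums over \(\RR\). If \(\alpha(r)\ge1/2\), set \(V_{a,r}=0\) for all \(a\). Otherwise every distance \(|x_{ab}|\) is less than \(r/2\) or greater than \(2r\). The relation \(|x_{ab}|<r\) is then an equivalence relation, and its classes have diameter at most \(\alpha(r)r\). Choose a representative of each class, with \(x_0\) representing its own. If \(\bar x\) represents the class of \(x_a\), set
\[
 V_{a,r}=M_{\bar x,r}(x_a)(x_a-\bar x).
\]
In both cases, Lemma~\ref{lem:scales} gives
\begin{equation}\label{eq:V}
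 V_{0,r}=0,\qquad|V_{a,r}|\le C\alpha(r)r,\qquad|V_{a,r}|\le Cr,\qquad
 |df(x_a)V_{a,r}|\le C\alpha(r)|f(x_a)|.
\end{equation}
We claim that
\begin{multline}\label{eq:one-scale}
 \nabla\varphi_r(x_a)-\nabla\varphi_r(x_b)+V_{a,r}-V_{b,r}\\
 =\mathbf 1_{\{r>|x_{ab}|\}}\,x_{ab}+O\bigl((\alpha(r)+\beta(r))|x_{ab}|\bigr).
\end{multline}
If \(r\le|x_{ab}|\), the left side is \(O(r)\), and \(r\le\alpha(r)|x_{ab}|\). If \(r>|x_{ab}|\) and \(\alpha(r)\ge1/2\), the left side is \(O(|x_{ab}|)\) by \eqref{eq:mollify}. In the remaining case the two points have the same representative \(\bar x\). By \eqref{eq:mollify} and \eqref{eq:scale2}, the left side is then
\[
 \bigl(\nabla^2\varphi_r(\bar x)+M_{\bar x,r}(\bar x)\bigr)x_{ab}+O(\alpha(r)|x_{ab}|),
\]
and \eqref{eq:scale1} proves the claim.

Define
\[
 Y_a=\zeta_a-\sum_{r\in\RR}\bigl(\nabla\varphi_r(x_a)+V_{a,r}\bigr).
\]
Then \(Y_0=0\). The number of scales exceeding \(|x_{ab}|\) is \(\log(1/|x_{ab}|)+O(1)\). Summing \eqref{eq:one-scale} and subtracting from \eqref{eq:zeta} therefore gives \(|Y_a-Y_b|\le C|x_{ab}|\). Together with \eqref{eq:zeta} and \eqref{eq:V}, this shows that \(Y_a\in\KK(x_a)\) for \(a\ge1\), if \(C\) is large. The finiteness principle completes the proof.
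\end{proof}

\section{Total instability and asymptotic motions}\label{sec:virial}

\begin{proof}[Proof of Theorem~\ref{thm:total}]
Consider a motion of energy \(E\le0\) in \(B_{r_1}\cap\{f>0\}\), and put \(P=g(q)[A(q),\dot q]\). This function of time is locally Lipschitz. By \eqref{eq:motion}, almost everywhere
\[
 \dot P=g\Bigl[\frac d{dt}A(q),\dot q\Bigr]+\frac12(\partial_Ag)[\dot q,\dot q]+df(A),
 \qquad \frac d{dt}A(q)=\nabla^2\Phi(q)\dot q+O(|\dot q|).
\]
We have \(g=I+O(|q|)\) and \(|\dot q|_g^2=2(E+f)\le2f\). Proposition~\ref{prop:euler} therefore gives the virial inequality
\begin{equation}\label{eq:virial}
 \dot P\ge|\dot q|_g^2\log\frac1{|q|}+f\Bigl((1-C|q|)\log\frac1f-C\Bigr).
\end{equation}

\emph{Negative energy.}
If \(E<0\), then \(f\ge|E|\) along the motion. Choose \(\epsilon<r_1\) so small that, on \(B_\epsilon\cap\{f>0\}\), the last bracket in \eqref{eq:virial} is at least \(2\) and \(|A|_g^2\le1/2\). While the motion is in \(B_\epsilon\) we have \(P^2\le f\), and hence
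\[
 \dot P\ge2f\ge|E|+P^2.
\]
Thus \(\arctan(P/\sqrt{|E|})\) increases at a rate at least \(\sqrt{|E|}\). This proves (1).

\emph{A lower bound for the speed at zero energy.}
By curve selection there are \(p>0\) and nonzero points \(x_k\to0\) with \(f(x_k)\ge|x_k|^p\). Start a zero-energy motion at \(x_k\) in the direction of \(A(x_k)\). Parametrize it by \(g\)-arclength \(s\), starting from the \(g\)-length \(s_k\) of the segment \([0,x_k]\). We consider \(s\le s_0\), where \(s_0\) is small and independent of \(k\).

Since \(|q|\le s(1+Cs)\), estimate \eqref{eq:A-size} gives a constant \(C_1>0\) with
\[
 |A(q)|_g\le s\sigma,\qquad\sigma=\sigma(s):=\log(1/s)+C_1.
\]
Write \(u=|\dot q|_g=\sqrt{2f}<1\). As long as \(u>0\), \eqref{eq:virial} implies
\begin{equation}\label{eq:virial-s}
 \frac{dP}{ds}\ge u\Bigl(\sigma-C_2+(1-C_2s)\log\frac1u\Bigr)
\end{equation}
for a constant \(C_2>0\). For small \(s_0\) the right side is positive and increasing in \(u\in(0,1]\). Hence \(P\) increases from a positive initial value. Since \(u\ge w:=P/(s\sigma)\), the speed stays away from zero, and the motion reaches \(s=s_0\).

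We may replace \(u\) by \(w\) on the right of \eqref{eq:virial-s}. Using \((s\sigma)'=\sigma-1\), we get
\[
 s\sigma\frac{w'}w\ge(1-C_2s)\log\frac1w-C_2.
\]
Consequently \(\rho=\sigma^{-1}\log(1/w)\) satisfies
\[
 \rho'\le\frac{C_2}\sigma\rho+\frac{C_2}{s\sigma^2}.
\]
Both coefficients are integrable on \((0,s_0)\). The initial values \(\rho(s_k)\) are bounded, because \(w(s_k)/u(s_k)\to1\) by \eqref{eq:A-size} and \(u(s_k)\ge|x_k|^{p/2}\). Gronwall's inequality bounds \(\rho\) uniformly in \(k\). There is thus \(K>1\), independent of \(k\), such that
\begin{equation}\label{eq:speed}
 u(s)\ge s^K\qquad(s_k\le s\le s_0).
\end{equation}

\emph{Passage to the limit.}
In the parameter \(s\), the equation of motion is a \(C^1\) system on \(\{\dot q\ne0\}\). Pass to a subsequence whose states at \(s_0\) converge. By \eqref{eq:speed}, the solutions converge on compact subsets of \((0,s_0]\). The limit has zero energy and satisfies \(|q(s)|\le2s\) and \(s^K\le u(s)\le Cs\). The last bound holds because \(f(q)=O(|q|^2)\). Run this solution backwards from \(s_0\), so that \(\dot s=-u(s)\). The upper bound on \(u\) shows that it exists for all \(t\ge0\). The lower bound gives \(s(t)=O(t^{-1/(K-1)})\). Its length is \(s_0\). This proves (2).
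\end{proof}

\section{Formal motions on the set of minima}\label{sec:hahn}

From here to the end of Section~\ref{sec:transport}, \(0\) is a non-strict local minimum and \(g\) is \(C^\infty\). Decrease \(r_0\) so that \(U\ge0\) on \(\overline B_{2r_0}\). The origin is a non-isolated point of
\[
 Z=\{q\in\overline B_{r_0}:U(q)=0\}.
\]
For \(\lambda\ge0\) define the closed set
\begin{equation}\label{eq:reactions}
 \NN_\lambda=\Bigl\{(x,\nu)\in Z\times\R^n:\
 \nu\cdot(q-x)+\frac\lambda2|q-x|^2\ge0\ \text{ for all }q\in Z\Bigr\}.
\end{equation}
Such a vector \(\nu\) is a reaction force that \(Z\) can exert at \(x\). We seek a curve in \(Z\) whose acceleration is a reaction of this kind.

\subsection{Hahn series and inertia}
Let \(\HH=\R((t^\Q))\) be the field of series with well-ordered rational support, ordered so that \(t\) is a positive infinitesimal. Write \(\val\) for the least exponent of a series or a vector of series, and put \(D=t\,d/dt\). Formal power series can be evaluated at arguments of positive valuation, and the chain rule holds for \(D\).

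\begin{externaltheorem}[van den Dries--Macintyre--Marker {\cite[\S2]{DMM}}]
With restricted analytic functions interpreted by their Taylor series, \(\HH\) is an elementary extension of \(\R_{\rm an}\).
\end{externaltheorem}

Each definable set \(S\) thus has an extension \(S(\HH)\) with the same first-order properties. We refer to this as \emph{transfer}. A definable subset of \(\R\) contains an interval \((0,\delta)\) exactly when its extension contains \(t\). The germ at \(0^+\) of a definable function is a convergent Puiseux series, and this series is its value at \(t\in\HH\).

For a curve \(x(t)\) put
\begin{equation}\label{eq:inertia}
 \II[x]=g(x)(D^2x-Dx)+\Gamma(x)[Dx,Dx].
\end{equation}
This is \(t^2\) times the left side of \eqref{eq:motion}. For \(x\in\HH^n\) with \(\val x\ge1\), we define \(\II[x]\) by using the Taylor series of \(g\) at zero. The difference \(\II[x]-(D^2-D)x\) is a formal power series in \((x,Dx,D^2x)\) without constant or linear terms. Set \(c(\sigma)=\sigma(\sigma-1)\). For \(\val x,\val x'\ge1\) and real \(\sigma>1\), it follows that
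\begin{equation}\label{eq:inertia-difference}
 \val(x'-x)\ge\sigma\quad\Longrightarrow\quad
 \val\bigl(\II[x']-\II[x]-c(\sigma)(x'-x)\bigr)>\sigma.
\end{equation}

\begin{lemma}[Nearest points]\label{lem:nearest}
Let \(\Lambda>0\) be real, let \(a\in\HH^n\), and let \(x'\) be a point of \(Z(\HH)\) nearest to \(a\). Then \((x',\Lambda(x'-a))\in\NN_\Lambda(\HH)\). If \((x,\nu)\in\NN_\lambda(\HH)\) for a real \(\lambda<\Lambda\), then
\[
 \val(x'-x)\ge\val(x-\nu/\Lambda-a).
\]
\end{lemma}
\begin{proof}
Nearest points exist by transfer. The first assertion is the expansion of \(|q-a|^2\ge|x'-a|^2\) about \(x'\). For the second, put \(y=x'-x\) and \(b=x-\nu/\Lambda-a\). Then
\[
 0\ge|x'-a|^2-|x-a|^2=|y|^2+\frac2\Lambda\nu\cdot y+2b\cdot y
 \ge\Bigl(1-\frac\lambda\Lambda\Bigr)|y|^2-2|b||y|.\qedhere
\]
\end{proof}

\subsection{An exact Hahn motion}
We now match the quadratic coefficient in \eqref{eq:reactions} to the inertial coefficient \(c(\sigma)\), and continue transfinitely. This idea is taken from Yuan \cite[\S\S3--4]{Yuan}. Here the minimum problems are nearest-point problems, and one argument handles both successor and limit steps.

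Curve selection gives a Puiseux arc in \(Z\) issuing from zero. Parametrized by the distance to zero, it is a series \(x_0\) with \(\val(x_0-te)>1\) for some unit vector \(e\in\R^n\).

\begin{definition}
A pair \((x,\sigma)\), with \(x\in Z(\HH)\), \(\val(x-te)>1\), and \(\sigma>1\) real, is \emph{admissible} if there are a real number \(\lambda\in[0,c(\sigma))\) and a vector \(\nu\) with
\[
 (x,\nu)\in\NN_\lambda(\HH),\qquad\val(\II[x]-\nu)\ge\sigma.
\]
\end{definition}

\begin{proposition}\label{prop:hahn}
There are \(\widehat x\in Z(\HH)\) and a real \(\lambda\ge0\) such that
\[
 \val(\widehat x-te)>1,\qquad\widehat z:=(\widehat x,\II[\widehat x])\in\NN_\lambda(\HH).
\]
\end{proposition}
\begin{proof}
Since \(\val\II[x_0]>1\), the pair \((x_0,\sigma)\) is admissible for \(\sigma\) near \(1\), with \(\nu=0\) and \(\lambda=0\). Order admissible pairs by declaring \((x,\sigma)\prec(x',\sigma')\) if \(\sigma<\sigma'\) and \(\val(x'-x)\ge\sigma\). Choose a maximal chain \((x_\beta,\sigma_\beta)\), with associated \(\nu_\beta\) and \(\lambda_\beta\), and let \(L=\sup\sigma_\beta\).

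The truncations of the \(x_\beta\) below \(\sigma_\beta\) are initial segments of one another. Their union therefore has well-ordered support, and defines \(\widehat x\in\HH^n\). By \eqref{eq:inertia-difference},
\begin{equation}\label{eq:chain}
 \val(\widehat x-x_\beta)\ge\sigma_\beta,\qquad
 \val(\II[\widehat x]-\nu_\beta)\ge\sigma_\beta\qquad\text{for all }\beta.
\end{equation}

Suppose \(L<\infty\), and put \(\Lambda=c(L)\). Then \(\Lambda>\lambda_\beta\) for every \(\beta\). Let \(x'\in Z(\HH)\) be nearest to \(\widehat x-\II[\widehat x]/\Lambda\), and put \(\nu'=\II[\widehat x]+\Lambda(x'-\widehat x)\). Lemma~\ref{lem:nearest} and \eqref{eq:chain} give \((x',\nu')\in\NN_\Lambda(\HH)\) and \(\val(x'-x_\beta)\ge\sigma_\beta\) for all \(\beta\). Hence \(\val(x'-\widehat x)\ge L\). By \eqref{eq:inertia-difference}, the residual
\[
 \II[x']-\nu'=\II[x']-\II[\widehat x]-c(L)(x'-\widehat x)
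\]
has valuation greater than \(L\). So \((x',\sigma')\) is admissible for some \(\sigma'>L\), and it lies above the whole chain. This contradicts maximality.

Therefore \(L=\infty\), and \(\widehat z\) is a limit of the pairs \((x_\beta,\nu_\beta)\) in the order topology. Let \(\Lambda\in\HH\) exceed every real number. The set \(\NN_\Lambda(\HH)\) is closed by transfer and contains all these pairs, so it contains \(\widehat z\). Again by transfer, the set of \(\Lambda\ge0\) with \(\widehat z\in\NN_\Lambda(\HH)\) has a least element. This element is not infinitely large, since half of it would also belong to the set. Any larger real number can serve as \(\lambda\).
\end{proof}

\section{The support of the formal motion}\label{sec:support}

Call a Hahn series \emph{left-finite} if it has finitely many exponents below each real bound. We show that \(\widehat z\) is left-finite, so that its truncations are real functions of \(t\).

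\begin{lemma}\label{lem:ode}
There are formal series \(Q\in\R[[x,v]]^n\) and \(\Delta\in\R[[x]]\) such that \(\Delta(\widehat x)\ne0\) and
\[
 D^2\widehat x=Q(\widehat x,D\widehat x)/\Delta(\widehat x).
\]
\end{lemma}
\begin{proof}
Let \(\mathfrak p\subset\R\{x\}\) be the ideal of analytic germs vanishing at \(\widehat x\). It contains \(U\). Choose a tuple \(F=(F_1,\ldots,F_k)\) of elements of \(\mathfrak p\), with \(k\) maximal, whose Jacobian matrix \(J\) has rank \(k\) at \(\widehat x\). Let \(\xi\) be any column of the analytic matrix
\[
 \det(JJ^T)I-J^T\operatorname{adj}(JJ^T)J,
\]
understood as \(I\) if \(k=0\). At \(\widehat x\) these columns span \(\ker J\). By maximality, \(dG(\widehat x)\) lies in the row space of \(J(\widehat x)\) for every \(G\in\mathfrak p\). Thus the derivation \(\xi\) maps \(\mathfrak p\) into itself.

Let \(Z'\subset Z\) be the common zero set, in a small ball, of finitely many generators of \(\mathfrak p\). Along an integral curve of \(\xi\) these generators satisfy a homogeneous linear system, so the local flow of \(\xi\) preserves \(Z'\). Let \((x,\nu)\in\NN_\lambda\) with \(x\in Z'\). Differentiating the inequality in \eqref{eq:reactions} along this flow at \(q=x\) gives \(\nu\cdot\xi(x)=0\). By transfer the same holds at \(\widehat z\). Hence \(\II[\widehat x]=J^T\mu\) for some \(\mu\in\HH^k\), where from now on all coefficients are evaluated at \(\widehat x\). Equivalently,
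\[
 D^2\widehat x=D\widehat x+g^{-1}\bigl(J^T\mu-\Gamma[D\widehat x,D\widehat x]\bigr).
\]
Differentiating \(F(\widehat x)=0\) gives \(JD\widehat x=0\) and \(JD^2\widehat x=-d^2F[D\widehat x,D\widehat x]\). Therefore
\[
 (Jg^{-1}J^T)\mu=Jg^{-1}\Gamma[D\widehat x,D\widehat x]-d^2F[D\widehat x,D\widehat x].
\]
The matrix on the left is positive definite over \(\HH\). Take \(\Delta=\det(Jg^{-1}J^T)\) and apply Cramer's rule.
\end{proof}

This equation is not algebraic. We replace it by an approximate algebraic relation, and then use a Newton polygon argument of the kind found in \cite{GS,Cano}.

\begin{proposition}\label{prop:left-finite}
All coordinates of \(\widehat z\) are left-finite.
\end{proposition}
\begin{proof}
By \eqref{eq:inertia} it suffices to treat a coordinate \(y\) of \(\widehat x\). Suppose that \(y\) is not left-finite. Its first terms are then \(c_it^{\mu_i}\), \(i=1,2,\ldots\), with \(c_i\ne0\) and \(1\le\mu_i\uparrow L<\infty\). Put \(\mathbf y=(y,Dy,\ldots,D^{2n}y)\).

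\emph{An approximate relation.}
By Lemma~\ref{lem:ode} there are an integer \(b\ge0\) and a vector \(\mathbf Q\) of formal series with \(\mathbf y=\mathbf Q(\widehat x,D\widehat x)/\Delta(\widehat x)^b\). Fix an integer \(k>L+b\val\Delta(\widehat x)\). For a real polynomial \(P\) of degree at most \(d\) in \(2n+1\) variables, \(\Delta^{bd}P(\mathbf Q/\Delta^b)\) is a formal series in \(2n\) variables. Its vanishing to order \(kd\) imposes at most \((kd)^{2n}\) linear conditions on \(P\). The space of such polynomials has dimension at least \(d^{2n+1}/(2n+1)!\). Since \(\widehat x\) and \(D\widehat x\) have valuation \(1\), for large \(d\) we find \(P\ne0\) with
\begin{equation}\label{eq:siegel}
 \deg P\le d,\qquad\val P(\mathbf y)>dL.
\end{equation}

\emph{Initial forms.}
Put \(p_i=c_i(1,\mu_i,\ldots,\mu_i^{2n})\) and \(\mathbf y_i=\sum_{j<i}p_jt^{\mu_j}\). Write
\begin{equation}\label{eq:initial}
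 P(\mathbf y_i+t^{\mu_i}X)=t^{\kappa_i}\Psi_i(X),
\end{equation}
where the coefficients of \(\Psi_i\) have nonnegative valuation and its reduction \(\overline\Psi_i\in\R[X]\) is nonzero. The top homogeneous part of \(P\) shows that \(\kappa_i\le dL\). Hence \eqref{eq:siegel} forces \(\overline\Psi_i(p_i)=0\). Let \(H_i\) be the lowest nonzero homogeneous part of \(\overline\Psi_i(p_i+X)\), and let \(l_i\ge1\) be its degree.

Put \(\varepsilon=\mu_{i+1}-\mu_i\). Up to a power of \(t\), the polynomial \(\Psi_{i+1}(X)\) equals \(\Psi_i(p_i+t^\varepsilon X)\). The part of degree \(j\) of the latter has valuation at least \(j\varepsilon\), and for \(j=l_i\) its leading term is \(t^{l_i\varepsilon}H_i\). It follows that
\[
 \deg\overline\Psi_{i+1}\le l_i\le\deg\overline\Psi_i,
\]
and that \(H_i\) is the top part of \(\overline\Psi_{i+1}\) when the first inequality is an equality. The degrees are eventually constant. So there is one homogeneous polynomial \(H\ne0\), of degree \(l\ge1\), such that \(\overline\Psi_i(X)=H(X-p_i)\) for all large \(i\).

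\emph{New denominators.}
Let \(G_i\subset\Q\) be the group generated by \(\mu_1,\ldots,\mu_{i-1}\). It is discrete, so \(\mu_i\notin G_i\) for infinitely many \(i\). The part of degree \(j\) of the left side of \eqref{eq:initial} has exponents in \(G_i+j\mu_i\). For these \(i\), the polynomial \(\overline\Psi_i\) therefore cannot have nonzero parts in both degrees \(l\) and \(l-1\). This means that \(p_i\cdot\nabla H=0\) for infinitely many \(i\). Any \(2n+1\) of the vectors \(p_i\) span \(\R^{2n+1}\), by Vandermonde's determinant. Thus \(H\) is constant, a contradiction.
\end{proof}

\section{Transport along convergent approximations}\label{sec:transport}

Fix \(\widehat z\) and \(\lambda\) as in Proposition~\ref{prop:hahn}. For \(z=(x,\nu)\in\NN_\lambda\) and \(y\in B_{r_0}\), put
\[
 F_1(z,y)=U(x+y),\qquad F_2(z,y)=\nu\cdot y+\frac\lambda2|y|^2.
\]
For real \(t>0\) we write \(\tau=\log t\), so that \(D=d/d\tau\).

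\begin{proposition}[Uniform transport]\label{prop:transport}
There is a constant \(K\) with the following property. For every integer \(N\ge2\) there are \(\delta>0\), a convergent Puiseux curve \(z:(0,\delta)\to\NN_\lambda\) with \(\val(z-\widehat z)>N\), and a map \(Y:(-\infty,\log\delta)\times B_{r_0}\to\R^n\) such that
\begin{gather}
 |Y(\tau,y)|\le K|y|,\qquad
 \bigl|(\partial_\tau+Y\cdot\nabla_y)F_i(z(t),y)\bigr|\le K|F_i(z(t),y)|\quad(i=1,2),\label{eq:transport}\\
 |Y(\tau,y)-Y(\tau',y')|\le K\bigl(|y-y'|+|y||\tau-\tau'|\bigr).\label{eq:transport-lip}
\end{gather}
\end{proposition}

It is essential that \(K\) does not depend on \(N\). We achieve this by applying Lemma~\ref{lem:log} to one tube which contains all the approximations.

\begin{proof}
\emph{A cell through the formal motion.}
Among the definable subsets of \((0,1)\times\{(x,\nu)\in\NN_\lambda:|\nu|\le1\}\) whose extensions contain \((t,\widehat z)\), choose one of least dimension. We may take it to be a \(C^1\) cell. Its first coordinate is not constant, since \(t\notin\R\). The cell is therefore parametrized by \(p=(t,w)\), where \(w\) consists of \(l\ge0\) coordinates of \(z\). It has the form
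\[
 \{(t,\Theta(t,w)):(t,w)\in\Omega\},
\]
with \(\Omega\subset\R^{1+l}\) bounded, open and definable, and \(\Theta:\Omega\to\NN_\lambda\) bounded, definable and \(C^1\). Let \(\widehat p=(t,\widehat w)\in\Omega(\HH)\) be the point with \(\Theta(\widehat p)=\widehat z\). By minimality, \(\widehat p\) lies in the extension of no definable subset of \(\Omega\) of dimension at most \(l\). We write \(F_i(p,y)\) for \(F_i(\Theta(p),y)\).

\emph{Arbitrary directions, with a polynomial loss.}
Apply Lemma~\ref{lem:log}(c) on \((\Omega\times B_{r_0})^m\), with points \((p_a,y_a)_{a=1}^m\), to the projection onto \(p_1\). Let the family consist of the functions \(F_i(p_a,y_a)\) and the coordinates of \(y_a\), \(y_a-y_b\) and \(p_a-p_b\). For almost every \(p\in\Omega\) we obtain a number \(\kappa\ge1\) with the following property. For every configuration and every index \(o\) with \(p_o=p\), there are linear maps \(P_a:\R^{1+l}\to\R^{1+l}\) and \(Q_a:\R^{1+l}\to\R^n\) such that
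\begin{equation}\label{eq:connection}
 \begin{gathered}
 P_o=I,\qquad\|P_a-P_b\|\le\kappa|p_a-p_b|,\\
 \|Q_a\|\le\kappa|y_a|,\qquad\|Q_a-Q_b\|\le\kappa|y_a-y_b|,\\
 |dF_i(p_a,y_a)(P_av,Q_av)|\le\kappa|v||F_i(p_a,y_a)|.
 \end{gathered}
\end{equation}
The case of general \(o\) follows by relabeling. Let \(\kappa(p)\) be one plus the infimum of the numbers with this property. This function is definable and finite almost everywhere.

Outside a definable set of dimension at most \(l\), both \(\kappa(p)\) and \(\|d\Theta(p)\|\) are finite and continuous. By transfer they are bounded, by an element of \(\HH\), near \(\widehat p\). Hence there is an integer \(M\ge1\) such that the ball of radius \(t^M\) about \(\widehat p\) lies in \(\Omega(\HH)\), and on this ball
\begin{equation}\label{eq:loss}
 \kappa(p)\le t^{-M},\qquad\|d\Theta(p)\|\le t^{-M}.
\end{equation}
Let \(w_k\) be the truncation of \(\widehat w\) to exponents at most \(k\). By Proposition~\ref{prop:left-finite} it is a finite sum. Define the tube map
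\[
 T(t,\omega)=\bigl(t,\,w_{2M}(t)+t^{2M}\omega\bigr),\qquad\omega\in\R^l,\quad|\omega|<1.
\]
By transfer there is \(\delta_0>0\) such that \(T(t,\omega)\in\Omega\) and \(\kappa(T(t,\omega))\le t^{-M}\) for real \(0<t<\delta_0\) and \(|\omega|<1\).

\emph{One direction, without loss.}
Apply Lemma~\ref{lem:log}(b) to configurations \((t_a,\omega_a,y_a)_{a=1}^m\) in \((0,\delta_0)\times\{|\omega|<1\}\times B_{r_0}\), with distinguished function \(t_1\). Let the family consist of
\begin{equation}\label{eq:family}
 t_a,\quad t_a-t_b,\quad F_i(T(t_a,\omega_a),y_a),
 \quad\text{and the coordinates of }\omega_a-\omega_b,\ y_a,\ y_a-y_b.
\end{equation}
We obtain \(C_0\) and \(\delta_1\le\delta_0\). Whenever \(t_1<\delta_1\), there is a vector \((\dot t_a,\dot\omega_a,\dot y_a)_a\) of norm at most \(C_0\), with \(\dot t_1=t_1\), along which each function \(F\) in \eqref{eq:family} has derivative at most \(C_0|F|\) in absolute value.

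Nothing chosen so far depends on \(N\). In the rest of the proof, constants depend only on \(n\), \(M\) and \(C_0\).

\emph{The approximation.}
Given \(N\), put \(p(t)=(t,w_{N+2M}(t))\) and \(z(t)=\Theta(p(t))\). The germ \(z\) is definable, so it is a convergent Puiseux series. The mean value inequality in \(\HH\) and \eqref{eq:loss} give \(\val(z-\widehat z)>N\). We have \(p(t)=T(t,\omega(t))\), where \(\omega(t)\) is a finite sum of terms with positive exponents. Choose \(\delta\le\delta_1\) such that \(|\omega|\), \(|D\omega|\), \(|D^2\omega|\) and \(|Dp|\) are less than \(1\) on \((0,\delta)\).

\emph{Selection on \(m\) points.}
Take \(m\) points \((\tau_a,y_a)\) whose times lie in a subinterval of \((-\infty,\log\delta)\) of length at most \(\varepsilon\le1\). Put \(t_a=\exp\tau_a\), \(\omega_a=\omega(t_a)\), \(p_a=p(t_a)\), and
\[
 \rho_{ab}=|y_a-y_b|+|y_a||\tau_a-\tau_b|.
\]
Use the vector found above, and set \(\theta_a=\dot t_a/t_a\). Then \(\theta_1=1\) and \(|\theta_a-\theta_b|\le C|\tau_a-\tau_b|\). Fix \(\varepsilon\), independently of \(N\), so that this forces \(1/2\le\theta_a\le2\). Define
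\[
 Y^0_a=\dot y_a/\theta_a,\qquad
 v_a=\bigl(0,\ t_a^{2M}(D\omega(t_a)-\dot\omega_a/\theta_a)\bigr).
\]
The differential of \(T\) sends \((\dot t_a,\dot\omega_a)/\theta_a\) to \(Dp(t_a)-v_a\). Hence, with \(F_i\) and \(dF_i\) evaluated at \((p_a,y_a)\),
\begin{equation}\label{eq:Y0}
 |Y^0_a|\le C|y_a|,\qquad|Y^0_a-Y^0_b|\le C\rho_{ab},\qquad
 |dF_i(Dp(t_a)-v_a,Y^0_a)|\le C|F_i|.
\end{equation}
Put \(\kappa=(\min_at_a)^{-M}\), so that \(\kappa(p_a)\le\kappa\) for all \(a\). The errors \(v_a\) are small enough to absorb the loss in \eqref{eq:connection}:
\begin{equation}\label{eq:v}
 |v_a|\le C\kappa^{-2},\qquad|v_a-v_b|\le C\kappa^{-2}|\tau_a-\tau_b|.
\end{equation}

Order the times \(\tau_a\), and split them into groups at every gap of length at least \(1/(2m\kappa)\). Within a group, \(|p_a-p_b|\le|\tau_a-\tau_b|\le1/(2\kappa)\). For each group choose an index \(o\) in it and take the maps of \eqref{eq:connection}. For \(a\) in that group we have \(\|P_a-I\|\le1/2\), and we set
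\[
 Y^1_a=Q_aP_a^{-1}v_a.
\]
Equations \eqref{eq:connection} and \eqref{eq:v} give
\begin{equation}\label{eq:Y1}
 |Y^1_a|\le C\kappa^{-1}|y_a|,\qquad|dF_i(v_a,Y^1_a)|\le C|F_i|.
\end{equation}
Within a group they also give \(|Y^1_a-Y^1_b|\le C\rho_{ab}\), since \(\|P_a^{-1}-P_b^{-1}\|\le4\kappa|\tau_a-\tau_b|\). For indices in different groups the same bound follows from \eqref{eq:Y1}, because \(\kappa^{-1}\le2m|\tau_a-\tau_b|\) and \(\kappa\ge1\). By \eqref{eq:Y0} and \eqref{eq:Y1}, the vectors \(Y_a=Y^0_a+Y^1_a\) satisfy \eqref{eq:transport} and \eqref{eq:transport-lip} at the \(m\) points, with a constant independent of \(N\).

\emph{Selection everywhere.}
Fix a time interval of length at most \(\varepsilon\) and a point \(\tau_0\) in it. On its product with \(B_{r_0}\setminus\{0\}\) use the metric
\[
 |y-y'|+\bigl|(\tau-\tau_0)|y|-(\tau'-\tau_0)|y'|\bigr|.
\]
It is within a factor \(2\) of \(|y-y'|+|y||\tau-\tau'|\). At each point, the conditions \eqref{eq:transport} define a compact convex set of vectors \(Y\). The finiteness principle gives a selection satisfying \eqref{eq:transport-lip} on this interval. Extend it by \(Y(\tau,0)=0\). This respects \eqref{eq:transport}, since \(F_i(z(t),0)\equiv0\).

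Finally, combine these selections by a partition of unity in \(\tau\), with supports in intervals of length \(\varepsilon\), bounded overlap, and derivatives \(O(1/\varepsilon)\). Convexity preserves \eqref{eq:transport}. The derivatives of the partition contribute \(O(|y||\tau-\tau'|/\varepsilon)\) to \eqref{eq:transport-lip}. All constants remain independent of \(N\).
\end{proof}

\section{Escape in the original system}\label{sec:main}

\subsection{A relative energy estimate}
\begin{proposition}\label{prop:nonstrict}
If \(g\) is \(C^\infty\) and \(0\) is a non-strict local minimum of the analytic potential \(U\), then \((0,0)\) is Lyapunov unstable.
\end{proposition}
\begin{proof}
Take \(K\), \(z=(x,\nu)\), \(Y\) and \(\delta\) from Proposition~\ref{prop:transport}, for an integer \(N\ge2\) to be chosen below. The real function \(\II[x](t)\) has the formal series \(\II[x]\) as its asymptotic expansion. By \eqref{eq:inertia-difference}, \(\val(\II[x]-\nu)>N\). After decreasing \(\delta\), all these objects are defined for \(0<t\le\delta\), we have \(5\delta<r_0\), and
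\begin{equation}\label{eq:approx}
 \begin{gathered}
 |\II[x]-\nu|\le t^N,\qquad|\nu|\le1,\qquad|\dot x|_g^2\le2,\\
 |x|\ge t/2,\qquad|x|+|Dx|+|D^2x|\le4t,\qquad6t^N\le t/4.
 \end{gathered}
\end{equation}

For \(0<t_0<\delta\) and \(h>0\), let \(q\) solve
\begin{equation}\label{eq:slow}
 \II[q]=-t^2h^{-1}\nabla U(q),\qquad q(t_0)=x(t_0),\quad\dot q(t_0)=\dot x(t_0).
\end{equation}
This is \eqref{eq:motion} with potential \(U/h\). Put \(y=q-x\). We work on the maximal subinterval of \([t_0,\delta]\), starting at \(t_0\), on which
\begin{equation}\label{eq:bootstrap}
 |y|+|Dy|\le t.
\end{equation}

\emph{Positivity.}
Since \(U(x(t_0))=0\), conservation of energy gives \(0\le U(q)\le h\). By compactness, the points of \(\overline B_{r_0}\) with \(U\le h\) approach \(Z\) uniformly as \(h\to0\). Moreover \(F_2(z,y)\ge0\) when \(x+y\in Z\), and \(F_2\) is uniformly Lipschitz in \(y\) on bounded sets. Hence
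\[
 F_2(z(t),y(t))\ge-\eta(h),
\]
where \(\eta(h)\ge0\) is independent of \(t\) and \(t_0\), and tends to zero with \(h\). Define
\begin{align*}
 W(\tau,y)&=t^2h^{-1}F_1(z(t),y)+F_2(z(t),y),\\
 \EE&=\tfrac12g(q)[Dy,Dy]-g(q)[Y,Dy]+(2K^2+1)|y|^2+W+2\eta(h),
\end{align*}
with \(Y\) and \(W\) evaluated at \((\tau,y(t))\). We have \(g[Y,Dy]\le\frac14g[Dy,Dy]+2K^2|y|^2\) and \(F_2+2\eta(h)\ge|F_2|\). Therefore
\begin{equation}\label{eq:coercive}
 \EE\ge\tfrac18\bigl(|y|^2+|Dy|^2\bigr)+t^2h^{-1}F_1+|F_2|.
\end{equation}

\emph{Growth.}
The implied constants in this step depend only on \(g\), \(\lambda\) and \(K\). By \eqref{eq:approx} and \eqref{eq:bootstrap},
\[
 \II[q]-\II[x]=g(q)D^2y+O(|y|+|Dy|).
\]
Since \(\nabla_yW=t^2h^{-1}\nabla U(q)+\nu+\lambda y\), equation \eqref{eq:slow} becomes
\begin{equation}\label{eq:relative}
 g(q)D^2y=-\nabla_yW+O\bigl(|y|+|Dy|+t^N\bigr).
\end{equation}
The matrix \(D(g(q))\) is bounded. By \eqref{eq:transport-lip}, \(Y\) is locally Lipschitz along the motion, with \(|DY|\le K(|y|+|Dy|)\) almost everywhere. Using \eqref{eq:relative}, we obtain almost everywhere
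\begin{align*}
 D\EE&=g(q)[D^2y,Dy-Y]+\partial_\tau W+\nabla_yW\cdot Dy+O\bigl(|y|^2+|Dy|^2\bigr)\\
 &=(\partial_\tau+Y\cdot\nabla_y)W+O\bigl(|y|^2+|Dy|^2+t^{2N}\bigr).
\end{align*}
By \eqref{eq:transport}, the first term is at most \((K+2)t^2h^{-1}F_1+K|F_2|\). With \eqref{eq:coercive} this gives
\begin{equation}\label{eq:gronwall}
 D\EE\le K_1\bigl(\EE+t^{2N}\bigr),
\end{equation}
where \(K_1>0\) is independent of \(N\), \(t_0\) and \(h\).

\emph{Choice of the parameters.}
Now fix \(N\ge\max\{K_1,2\}\). This fixes \(x\) and \(\delta\). Since \(\EE(t_0)=2\eta(h)\), integration of \eqref{eq:gronwall} gives
\[
 \EE(t)\le2\eta(h)(t/t_0)^{K_1}+\frac{K_1}{2N-K_1}t^{2N}.
\]
Given \(t_0\), choose \(h\le t_0^2\) with \(2\eta(h)\le t_0^{2N}\). Then \(\EE\le2t^{2N}\), and \eqref{eq:coercive} yields
\[
 |y|+|Dy|\le6t^N\le t/4.
\]
This improves \eqref{eq:bootstrap}, so the estimate holds up to \(t=\delta\). In particular \(|q(\delta)|\ge\delta/4\).

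The curve \(s\mapsto q(t_0+\sqrt h\,s)\) solves the original equation \eqref{eq:motion}. Its initial state \((x(t_0),\sqrt h\,\dot x(t_0))\) is \(O(t_0)\), and it reaches distance \(\delta/4\) from the origin. Since \(\delta\) does not depend on \(t_0\), the equilibrium is unstable.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalize \(U(0)=0\). A strict local minimum is stable by the Lagrange--Dirichlet theorem. A non-strict local minimum is unstable by Proposition~\ref{prop:nonstrict}. If \(0\) is not a local minimum, start at rest from points arbitrarily near \(0\) at which \(U<0\). These motions have negative energy, so they leave \(B_\epsilon\) by Theorem~\ref{thm:total}(1).
\end{proof}

\section{Examples and limits of the results}\label{sec:examples}

\subsection{The escape time}
Take \(n=1\), the Euclidean metric, and \(U=-q^{2k}\). By scaling, the motion starting at rest with energy \(E<0\) needs time \(c_k|E|^{-1/2+1/(2k)}\) to double its distance from zero. Thus no exponent smaller than \(1/2\) works in Theorem~\ref{thm:total}(1) for all analytic potentials.

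\subsection{A curved horn of minima}
With the Euclidean metric on \(\R^3\), consider
\[
 U=\bigl(q_3^2-(q_2-q_1^2)^3(2q_1^2-q_2)^3\bigr)^2.
\]
Its zero set consists of two sheets over \(q_1^2\le q_2\le2q_1^2\), joined along two cuspidal edges. The acceleration of the unit-speed motion along the edge \(q_2=q_1^2\) is an inner normal of the convex set \(\{q_2\ge q_1^2\}\), which contains \(Z\). This motion therefore has the property in Proposition~\ref{prop:hahn}, with \(\lambda=0\). Along the other edge the acceleration points away from \(Z\), and the inequality in \eqref{eq:reactions} fails for every \(\lambda\). So the guiding motion may lie entirely in the singular locus of \(Z\), and not every geodesic of a stratum qualifies.

\subsection{What is not asserted}
Yuan \cite[Proposition~10.1]{Yuan} shows that the exact identity \(dU(A)=U\) need not have a solution which is differentiable at the origin. This is consistent with Proposition~\ref{prop:euler}, whose field is not differentiable there and satisfies only an approximate identity.

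The proof for non-strict minima uses the whole Taylor series of \(g\). We do not know whether Proposition~\ref{prop:nonstrict} holds for every \(C^2\) metric. Magnetic terms are not considered. Theorem~\ref{thm:main} fails if they are allowed without restriction, since a constant nonzero magnetic field in the plane makes every equilibrium of \(U=0\) stable.

\end{document}
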